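\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\qed}{\hfill$\Box$}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\title{\sc Ergodic Geodesics in Carnot Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\sc abstract}

The reduced geodesic flow of a Carnot group can be nonintegrable and can contain horseshoes. Neither property says what a typical geodesic does. We construct Carnot groups of rank three with an open set of coadjoint orbits, each of which contains an energy level, a three-sphere, on which the flow is ergodic and has positive metric entropy. Behind this lies a theorem of classical mechanics: there is an open set of potential wells in the plane, and hence an open set of polynomial potentials, every one of which has an ergodic energy. We deduce that the sub-Laplacian is quantum ergodic, at this energy, in the corresponding irreducible representations.

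\section{Introduction}

The geodesics of a Carnot group are the straight lines of subRiemannian geometry, and they can be very crooked. Montgomery, Shapiro and Stolin \cite{MSS} showed that the reduced geodesic flow on the group of $4\times4$ unipotent matrices is not algebraically integrable. They called this flow chaotic, and suggested that its quantization should be chaotic too. Other nonintegrable examples have been found since \cite{BBKM,LS,BD}, and Butler \cite{Bu} proved that the flow of \cite{MSS} has horseshoes.

But a horseshoe has measure zero. None of these results prevents almost every reduced trajectory from being quasiperiodic. {\bf We show that a Carnot geodesic flow can be ergodic, with positive metric entropy, on an entire energy level, and that every coadjoint orbit in an open set can contain such a level.}

As in \cite{MSS}, the question comes down to a particle moving in the plane under a polynomial potential. Ergodic potentials are known on the torus, where they have Coulomb singularities \cite{Kn} or consist of rotationally symmetric pieces of finite range \cite{DL}. To our knowledge no polynomial potential in two or more degrees of freedom was known to have an ergodic compact energy level. The traditional candidate, the Yang--Mills potential $q_1^2q_2^2$, has a stable orbit, found numerically in \cite{DR}. Softening the walls of an ergodic billiard tends to create elliptic islands \cite{TR}. The recent results on the standard map \cite{OA,Sl} establish positive metric entropy, which does not imply ergodicity.

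We start from the billiard in a hyperbolic quadrilateral and soften its walls. The only dangerous trajectories are those which graze a wall. We take all four angles equal to $\pi/3$, so that the four walls form a {\em single} closed trajectory, and we use Calogero's three-body potential \cite{Ca} to carry grazing trajectories through the corners unharmed. Hyperbolicity then survives under one scalar condition: that the closed trajectory along the walls be at a saddle-node bifurcation. One condition can be met by adjusting the energy. This is why we obtain an open set of potentials.

Several ideas are borrowed. The use of a degenerate closed orbit to separate a focusing region from a negatively curved one is due to Donnay \cite{Do} and to Burns and Gerber \cite{BG1}. That ergodicity can survive perturbations which respect finitely many jets at degenerate points was shown for maps by Gerber \cite{Ge}; see also Liverani \cite{Li}. The method of increasing quadratic forms comes from Lewowicz \cite{Le} and Wojtkowski \cite{Wo}, and we conclude with a criterion of Katok and Burns \cite{KB}.

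\subsection{The geodesic flow}

A {\sc Carnot group} is a simply connected Lie group $G$ whose Lie algebra $\g=V_1\oplus\dots\oplus V_r$ is graded and is generated by a Euclidean space $V_1$. View an orthonormal basis $X_i$ of $V_1$ as a set of linear functions on $\g^*$. The geodesic flow reduces to the flow of $H=\frac12\sum X_i^2$ for the bracket $\{X,Y\}=-[X,Y]$ on $\g^*$.

The unreduced flow has no recurrence, since its geodesics leave every compact set \cite{LP}. The reduced flow preserves $H$ and the coadjoint orbits. The most one can ask for, then, is ergodicity on an energy level of a coadjoint orbit.

Call a regular energy level of a system with two degrees of freedom {\sc fully chaotic} if it is diffeomorphic to $S^3$ and its flow is a smooth time change of a volume preserving Bernoulli flow with nonzero Lyapunov exponents. On such a level the flow itself is ergodic for the Liouville measure and has a positive Lyapunov exponent almost everywhere. By Pesin's formula its metric entropy is positive.

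\section{The example}

Let $\g_d$ have the basis $X_1,X_2$ and $Z_{ij}$, where $i,j\ge0$ and $i+j\le d$. The nonzero brackets are
\[
[X_1,Z_{ij}]=Z_{i+1,j},\qquad [X_2,Z_{ij}]=Z_{i,j+1}\qquad(i+j<d).
\]
Declare $X_1,X_2,Z_{00}$ orthonormal. This defines a Carnot group of rank $3$ and step $d+1$. The algebra of \cite{MSS} is the quotient of $\g_2$ by $Z_{20}$ and $Z_{02}$. Since $\g_d$ has an abelian ideal of codimension two, its coadjoint orbits have dimension at most four.

\begin{theorem}\label{thm1}
For every sufficiently large even $d$ there is a nonempty open subset of $\g_d^*$ which is a union of four-dimensional coadjoint orbits, each of which contains a fully chaotic energy level. In particular, on each of these levels the reduced geodesic flow is ergodic and has positive metric entropy.
\end{theorem}

For a function $W$ on a plane domain, let $\Sigma_W=\{(q,p):|p|^2=W(q)\}$, with the flow of $\frac12(|p|^2-W)$. Replacing $W$ by $W+c$ amounts to changing the energy.

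\begin{theorem}\label{thm2}
There are a smooth closed topological disc $D\subset\R^2$, a function $W_*\in C^\infty(D)$ negative on $\partial D$, and an integer $N$ with the following property. For every smooth $W$ sufficiently close to $W_*$ in $C^N(D)$ there is a constant $c(W)$ such that $\Sigma_{W+c(W)}$ is fully chaotic. Moreover $c(W)\to0$ as $W\to W_*$.
\end{theorem}

{\bf Proof of Theorem \ref{thm1}, assuming Theorem \ref{thm2}.}
Identify $\g_d^*$ with the pairs $(p,F)$, where $p\in\R^2$ and $F$ is a polynomial of degree at most $d$, by $X_i=p_i$ and $Z_{ij}=\partial_1^i\partial_2^jF(0)$. The map
\[
T^*\R^2\to\g_d^*,\qquad (q,p)\mapsto(p,F(q+\cdot))
\]
is Poisson, and its image is a coadjoint orbit. (This is an instance of the reduction in \cite{BLP}.) If $F\to\infty$ at infinity, then $F$ is invariant under no translation and the map is a symplectomorphism onto the orbit. The Hamiltonian becomes
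\[
H=\tfrac12\bigl(|p|^2+F(q)^2\bigr).
\]

Multiplying $W_*$ by a positive constant only rescales $p$ and the time, so we may assume $W_*<1$. Choose $L$ with $D\subset\{|q|<L/2\}$. Extend $F_*=\sqrt{1-W_*}$ smoothly to $\{|q|\le2L\}$ so that $F_*>1+\gamma$ outside $D$, for some $\gamma>0$. Approximate it in $C^N$ by a polynomial $F_1$, and put $F=F_1+(|q|/L)^d$.

For large even $d$, the function $W=1-F^2$ is close to $W_*$ in $C^N(D)$, and $F>1+\gamma$ on the whole complement of $D$. The leading form of $F$ is positive definite, so the same holds for all nearby polynomials of degree $d$. For each of them the level $H=\frac12(1+c(W))$ is exactly $\Sigma_{W+c(W)}$. Their orbits fill an open subset of $\g_d^*$. \qed

\medskip
{\sc remark.} We obtain one ergodic energy on each orbit, so these levels have measure zero in $\g_d^*$. We claim nothing about the other energies, where ergodicity should not be expected in general \cite{MM}, nor about the group of \cite{MSS} itself. The degree $d$ is not made explicit, and the Bernoulli property is proved only after a time change.

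\medskip
The next three sections prove Theorem \ref{thm2}.

\section{A model for grazing trajectories}

Fix $T>0$. Given a canonical pair $(s,p)$ and a constant $g\ge0$, put
\begin{equation}\label{ABC}
A=s^2,\qquad B=sp,\qquad C=p^2+g/s^2 .
\end{equation}
Then $AC-B^2=g$, and
\[
\{A,B\}=2A,\qquad\{A,C\}=4B,\qquad\{B,C\}=2C .
\]
These brackets do not involve $g$. For $g>0$, (\ref{ABC}) identifies the half plane $s>0$ with a sheet $L_g$ of a hyperboloid. The limit $L_0$ is the cone $\R^2/\pm1$, the phase space of a particle reflected by a hard wall.

The function $A-C+2iB$ is a global coordinate on each $L_g$. Write it as $\zeta^2$, with $\zeta=x+ik$ defined up to sign, and put $\rho=|\zeta|$. On $L_0$ we have $\zeta=\pm(s+ip)$. The Hamiltonian $\frac12(C-A)$ generates a linear flow in $(A,B,C)$. On $L_0$ its time $T$ map is
\[
M=\begin{pmatrix}\cosh T&\sinh T\\ \sinh T&\cosh T\end{pmatrix}.
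\]
If $Q_\infty=\delta x\,\delta k$, then $M^*Q_\infty-Q_\infty$ is positive definite. We say that a map $f$ is {\sc asymptotic to} $M$, in a given limit, if $f(\zeta)=\pm M\zeta+o(\rho)$ and $Df=\pm M+o(1)$.

Our model lives on $L_1$, where we write $(\sigma,v)$ for $(s,p)$. Let $U_0=\frac12(\sigma^{-2}-\sigma^2)$. Choose $u\in C_c^\infty(0,\infty)$ so that $U=U_0+u$ satisfies:
\begin{itemize}
\item $U=\frac12(1-\sigma)^3$ near $\sigma=1$;
\item $U''<0$ on $(1,\infty)$;
\item $U>0$ and $\sqrt U$ is convex on $(0,1)$.
\end{itemize}
The required convex and concave interpolations exist. Indeed, near $0$ the function $\sqrt{U_0}$ is convex and its tangents meet the axis near $0$. For large $\sigma$ the function $U_0$ is negative and concave, and its tangents pass above $(1,0)$.

Let $h=\frac12v^2+U(\sigma)$, with vector field $X$ and time $T$ map $\Phi$. The only equilibrium is $o=(1,0)$, which is also the point $\rho=0$.

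Choose $u_1\in C_c^\infty(0,\infty)$ equal to $\sigma$ near $1$, and put $u_b=u+bu_1$ for $|b|\le1$. For a smooth $\chi:[0,T]\to[0,1]$, let $\Phi_{\chi,b}$ be the time $T$ map of
\[
\tfrac12v^2+U_0(\sigma)+\chi(\theta)u_b(\sigma)=\tfrac12(C-A)+\chi(\theta)u_b(\sqrt A),
\]
where $\theta$ is the time. Thus $\Phi=\Phi_{1,0}$.

\begin{lemma}\label{strip}
$\Phi_{\chi,b}$ is asymptotic to $M$ as $\rho\to\infty$, uniformly in $\chi$ and $b$.
\end{lemma}

{\bf Proof.} Multiply $(A,B,C)$ by $\mu^2$, where $1/\mu$ is the initial value of $\rho$. We are now on $L_{\mu^4}$, in a fixed annulus, with the Hamiltonian
\[
\tfrac12(C-A)+\mu^2\chi\,u_b(\sqrt A/\mu).
\]
On this annulus $L_{\mu^4}$ converges smoothly to $L_0$, and the first term generates $M$ in the limit.

The second term is supported where $A=O(\mu^2)$. There $C$ is bounded below, and $x_1=B/\sqrt C$, $k_1=\sqrt C$ are canonical coordinates with $A=x_1^2+\mu^4/k_1^2$. In them the second term reads
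\[
\mu^2\chi\;u_b\Bigl(\sqrt{(x_1/\mu)^2+\mu^2/k_1^2}\Bigr).
\]
Since $u_b$ vanishes near $0$, its first derivatives are $O(\mu)$ and its second derivatives are $O(1)$. It is supported in a strip $|x_1|=O(\mu)$. As $\dot x_1=k_1+o(1)$, trajectories cross this strip in time $O(\mu)$. By Gronwall's inequality its effect on the flow and on the linearized flow is $O(\mu)$. \qed

\medskip
Near $o$ we use the coordinates $(\xi,\eta)=(1-\sigma,-v)$, in which
\[
X=\eta\,\partial_\xi-\tfrac32\xi^2\partial_\eta .
\]
``Homogeneous'' will refer to the dilations $D_\lambda(\xi,\eta)=(\lambda^2\xi,\lambda^3\eta)$. They preserve $X$ up to a constant factor.

\begin{lemma}\label{form}
There is a smooth field $Q$ of quadratic forms on $L_1\setminus\{o\}$ with the following properties, where $\ell=Q(X,X)$.
\begin{enumerate}
\item[(i)] $\Phi^*Q-Q$ is positive definite, and $\ell\circ\Phi>\ell$.
\item[(ii)] Near $o$, $Q$ and $\ell$ are homogeneous, $\mathcal L_XQ$ is positive definite, and $X\ell>0$.
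\item[(iii)] As $\rho\to\infty$, $Q=Q_\infty+o(1)$ and $\ell=xk+o(\rho^2)$.
\end{enumerate}
\end{lemma}

{\bf Proof.} Start with $Q_0=\delta\sigma\,\delta v$. Its derivative $\mathcal L_XQ_0=\delta v^2-U''\delta\sigma^2$ is positive definite where $\sigma>1$. This region contains $\{h\le0\}\setminus\{o\}$.

A trajectory of energy $e>0$ spends one interval of time, of length $\Theta(e)$, in $\{\sigma\le1\}$. There $\xi$ is a concave function $\xi(Y)$ of $Y=\sqrt U$, and
\[
\Theta(e)=\sqrt2\int_0^{\pi/2}\xi'(\sqrt e\,\sin\varphi)\,d\varphi .
\]
Hence $\Theta'\le0$. On $\{h>0\}$ use the coordinates $e$ and $\vartheta$, where $\vartheta$ is the time elapsed since the turning point, so that $X=\partial_\vartheta$. At $\sigma=1$ we have $\vartheta=\mp\Theta/2$ and $U'=0$, which gives
\[
Q_0=\delta e\,\bigl(\delta\vartheta\pm\tfrac12\Theta'\delta e\bigr).
\]
So the total change of $Q_0$ across $\{\sigma\le1\}$ is $-\Theta'\delta e^2\ge0$.

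We now spread this change evenly. Let $\psi=\psi_0(\xi/e^{1/3})$, where $\psi_0:\R\to[0,1]$ is smooth, equals $1$ on $[-1,\infty)$, and vanishes on $(-\infty,-2]$. By what we have shown,
\[
m(e)=\int\psi\,\partial_\vartheta Q_0\,d\vartheta\Big/\int\psi\,d\vartheta
\]
is positive definite. Define $Q_1$ by
\[
\partial_\vartheta Q_1=(1-\psi)\,\partial_\vartheta Q_0+\psi\,m(e),
\]
with $Q_1=Q_0$ for very negative $\vartheta$. Then $Q_1=Q_0$ wherever $\xi\le-2e^{1/3}$. Put $Q_1=Q_0$ on $\{h\le0\}$ as well. The result is smooth away from $o$, and $\mathcal L_XQ_1$ is positive definite. Near $o$ the construction commutes with the dilations, so $Q_1$ is homogeneous there.

By Lemma \ref{strip}, $\Phi^*Q_\infty-Q_\infty$ is positive definite on $\{h\ge e_1\}$ if $e_1$ is large. Let
\[
Q=\kappa(h)\,Q_1+(1-\kappa(h))\,Q_\infty,
\]
where $0\le\kappa\le1$, with $\kappa=1$ on $(-\infty,e_1]$ and $\kappa=0$ on $[2e_1,\infty)$. Since $h$ and $X$ are invariant, (i) and (ii) follow.

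If $\rho\to\infty$ with $h\le2e_1$, then $\sigma\to\infty$. So $Q_1=Q_0$ eventually, and $\zeta^2=(\sigma+iv)^2-\sigma^{-2}$ shows that $Q_0=Q_\infty+o(1)$. Finally, differentiating $\zeta^2$ along $X$ gives $X=k\,\partial_x+x\,\partial_k+O(1)$. This proves (iii). \qed

\medskip
Call a map $\Psi$ {\sc monotone} at $z$, for the pair $(Q,\ell)$, if $\Psi^*Q-Q$ is positive definite at $z$ and $\ell(\Psi z)>\ell(z)$. By Lemmas \ref{strip} and \ref{form} we can fix $R$ so that every $\Phi_{\chi,b}$ is monotone on $\{\rho\ge R\}$ and maps this set into $\{\rho>2\}$. Inside this radius, monotonicity survives under one condition.

\begin{lemma}\label{stable}
There are a $C^3$ neighborhood $\mathcal N$ of $\Phi$ on $\{\rho\le R\}$ and a $C^1$ function $\tau:\mathcal N\to\R$ with $\tau(\Phi)=0$ and $\partial_b\tau(\Phi_{1,b})|_{b=0}=T$, such that the following holds.

Every area preserving $\Psi\in\mathcal N$ with $\tau(\Psi)=0$ has a fixed point $o'$ near $o$. It is monotone on $\{\rho\le R\}\setminus\{o'\}$ for a pair $(Q',\ell')$ which is continuous away from $o'$ and equals $(Q,\ell)$ on $\{\rho\ge1\}$.
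\end{lemma}

{\bf Proof.} Near $o$ the map $\Phi$ has the form
\begin{equation}\label{cusp}
(\xi,\eta)\mapsto\bigl(\xi+T\eta+S_1,\ \ \eta-\tfrac32T\xi^2+S_2\bigr).
\end{equation}
Here $S_1$ and $S_2$ vanish to second order, and $S_2$ has no $\xi^2$ term.

For $\Psi=(\Psi_1,\Psi_2)$ near $\Phi$, solve $\Psi_1(\xi,\eta)=\xi$ for $\eta=\eta(\xi)$. The function $\Psi_2(\xi,\eta(\xi))-\eta(\xi)$ has a unique nondegenerate maximum near $0$. Let $\tau(\Psi)$ be its value there. The parameter $b$ adds $b$ to $\dot\eta$ near $o$, and this gives $\partial_b\tau=T$.

If $\tau(\Psi)=0$, the maximum occurs at a fixed point $o'$, and $D\Psi(o')$ fixes the vector $(1,\eta')$. Since $\Psi$ preserves area, $D\Psi(o')$ is unipotent. An affine change of coordinates close to the identity therefore brings $\Psi$ to the form (\ref{cusp}), with uniform $C^3$ bounds on $S_1$ and $S_2$. (Move $o'$ to the origin, normalize the linear part, and use a homothety to adjust the coefficient of $\xi^2$.) Extend this change to a diffeomorphism which is $C^1$ close to the identity and equal to it on $\{\rho\ge1\}$. Let $(Q',\ell')$ be the pair given by $(Q,\ell)$ in the new coordinates.

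In these coordinates, (\ref{cusp}) implies
\[
D_\lambda^{-1}\Psi D_\lambda=\mathrm{id}+\lambda TX+O(\lambda^2)
\]
in $C^1$ on compact sets, uniformly in $\Psi$. Extend $Q$ and $\ell$ from a neighborhood of $o$ by homogeneity. On the curve $\xi^6+\eta^4=1$ the rescaled map changes $Q$ by $\lambda T\mathcal L_XQ+O(\lambda^2)$, and it changes $\ell$ by $\lambda T\,X\ell+O(\lambda^2)$. Both changes are positive for small $\lambda$. By homogeneity, $\Psi$ is monotone on a punctured neighborhood of the origin which does not depend on $\Psi$.

On the remaining compact set, monotonicity follows from Lemma \ref{form}(i) once $\mathcal N$ is small. \qed

\section{Softening a billiard}

Let $\Pi$ be the regular quadrilateral with angles $\pi/3$ in the hyperbolic plane, and from now on let $T$ be its perimeter. Reflections in the sides of $\Pi$ generate a tiling. Billiard trajectories, including those which hit a vertex, are hyperbolic geodesics folded into $\Pi$.

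Because $\pi/3$ divides $\pi$ an odd number of times, a trajectory running along one side continues along the next. So $\partial\Pi$, traversed in the two directions, gives two closed trajectories $\Gamma^\pm$ of length $T$. Near a side we use Fermi coordinates $(s,\theta)$. Here $s$ is the distance to the side, $\theta$ is arclength along $\partial\Pi$, and $|p|^2=p_s^2+p_\theta^2/\cosh^2s$.

Choose a smooth positive function $V$ on the interior of $\Pi$ with two properties.
\begin{itemize}
\item Near each vertex, in polar coordinates with $0<\varphi<\pi/3$,
\[
V=\frac{9}{2\sinh^2r\,\sin^23\varphi}=\sum_{j=0}^2\frac1{2\sinh^2d_j},
\]
where the $d_j$ are the distances to the three mirrors through the vertex.
\item Near every other boundary point, $V-1/(2s^2)$ is a smooth function of $(s^2,\theta)$.
\end{itemize}
The first formula has the second property. So $V$ is obtained by gluing it to $1/(2\sinh^2s)$ with cutoffs that are even in $s$.

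Consider the level $\frac12$ of $H_g=\frac12|p|^2+gV$. Over the interior we describe states by $(q,p)$. Near a side we describe them by $(A,B,C,\theta,p_\theta)$, where $A,B,C$ are formed from $(s,p_s)$ as in (\ref{ABC}). Convergence of states will always refer to these variables.

\begin{lemma}\label{smooth}
The flow of $H_g$ extends smoothly to $g=0$, where it is the billiard flow. That is, near any billiard segment whose ends are not vertices, the final values of the above variables are smooth functions of their initial values and of $g\ge0$.
\end{lemma}

{\bf Proof.} Near a side,
\[
H_g=\tfrac12C+\frac{p_\theta^2}{2\cosh^2\sqrt A}+g\,V^{\rm reg}(A,\theta)
\]
with $V^{\rm reg}$ smooth. The brackets are polynomial, so the flow is smooth there. At $g=0$ it is the geodesic flow modulo the reflection.

This notion of smoothness does not depend on the use of Fermi coordinates. Let $(\tilde s,\tilde\theta)$ be other coordinates in which the reflection is $\tilde s\mapsto-\tilde s$. Then $\tilde s=cs$ and $\tilde p_s=mp_s+nsp_\theta$, where $c,m,n,\tilde\theta$ are smooth in $(A,\theta)$ and $cm=1$ at $A=0$. It follows that $\tilde A,\tilde B,\tilde p_\theta$ and
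\[
\tilde C=m^2C+2mnBp_\theta+n^2Ap_\theta^2+g\,(c^{-2}-m^2)/A
\]
are smooth in the old variables and $g$. So near a vertex we may use polar coordinates. Equivalently, we may use $r$, $p_r$ and
\[
z_1=\cos3\varphi,\qquad z_2=p_\varphi\sin3\varphi,\qquad\Lambda^2=p_\varphi^2+\frac{9g}{\sin^23\varphi}.
\]

Near the vertex $H_g=\frac12p_r^2+\Lambda^2/(2\sinh^2r)$. Thus $\Lambda$ is conserved, and $r$ moves as it does along a hyperbolic geodesic of angular momentum $\Lambda$. In the time $\int dt/\sinh^2r$ we have
\[
\dot z_1=-3z_2,\qquad\dot z_2=3\Lambda^2z_1 .
\]
Trajectories with $\Lambda$ bounded below stay away from the vertex. Consider one with small $\Lambda$ crossing a small disc $r\le r_0$. In the new time the crossing lasts $(\pi-\beta)/\Lambda$, where
\[
\beta=2\arcsin\frac{\Lambda}{\sqrt{1+\Lambda^2}\,\tanh r_0}.
\]
The crossing therefore reverses $p_r$ and sends $(z_1,z_2)$ to
\[
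-\Bigl(z_1\cos3\beta+z_2\,\frac{\sin3\beta}{\Lambda},\ \ z_2\cos3\beta-z_1\Lambda\sin3\beta\Bigr).
\]
Since $\beta$ is odd in $\Lambda$, this is a smooth function of $(z_1,z_2,\Lambda^2)$. The true duration of the crossing is smooth in $\Lambda^2$ as well. These formulas do not contain $g$, and at $g=0$ they describe the billiard. \qed

\medskip
Let $\chi=\chi_a(\theta)\in[0,1]$ be smooth, equal to $0$ within distance $2a$ of the vertices and to $1$ beyond distance $3a$. For $\eps$ much smaller than $a$, our Hamiltonian is
\begin{equation}\label{Heps}
\tfrac12|p|^2+\eps^4V+\eps^2\chi(\theta)\,u_b(s/\eps),
\end{equation}
at energy $\frac12$. Thus $g=\eps^4$. The last term is supported in four disjoint thin strips along the sides.

Put $\theta=0$ at the midpoint of a side. Let $f$ be the return map to the section $\theta=0$ near $\Gamma^+$, after one full turn. It preserves $ds\wedge dp_s$. We regard it as a map of $L_{\eps^4}$, and dividing $(A,B,C)$ by $\eps^2$ turns it into a map $\hat f$ of $L_1$.

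\begin{lemma}\label{limits}
Fix $a$ and let $\eps\to0$. The following hold uniformly in $b$.
\begin{enumerate}
\item[(i)] Trajectories with convergent initial states converge to a billiard trajectory on bounded time intervals, away from the instants at which the limit is at a vertex. If the limit is not $\Gamma^\pm$, the linearized flows between the remaining instants converge too.
\item[(ii)] $\hat f\to\Phi_{\chi,b}$ in $C^\infty$ on compact sets, together with the derivative in $b$.
\item[(iii)] $f$ is asymptotic to $M$ as $\rho\to0$ and $\eps/\rho\to0$.
\end{enumerate}
\end{lemma}

{\bf Proof.} The last term of (\ref{Heps}) contributes $O(\eps)$ to the equations for $(A,B,C,\theta,p_\theta)$. With Lemma \ref{smooth} this gives the convergence of trajectories. A billiard trajectory other than $\Gamma^\pm$ meets the sides transversally, that is, with $C>0$. So the estimate in the proof of Lemma \ref{strip} applies with $\mu=\eps$, and the linearized flows converge. This proves (i).

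For the rest, write $f$ as a composition of passages along sides and passages through corners, cutting at distance $a$ from the vertices. We divide $(A,B,C)$ by $\lambda^2$. For (ii) we take $\lambda=\eps$, and for (iii) we take $\lambda$ to be the initial value of $\rho$.

The last term of (\ref{Heps}) does not affect a corner passage. By Lemma \ref{smooth} and $g=AC-B^2$, such a passage is a smooth map of $(A,B,C)$ near $0$, independent of $\eps$. It fixes $0$. On $L_0$ it is the billiard map, whose linearization is the Jacobi equation $s''=s$ over a length $2a$. The cone $L_0$ spans $\R^3$. Hence the derivative of the passage at $0$ is the time $2a$ map of $\frac12(C-A)$, and the rescaled passage converges in $C^\infty$ to this linear map.

Along a side use $\theta$ as the time. The Hamiltonian is then
\[
-p_\theta=-\cosh\sqrt A\;\sqrt{1-C-2gV^{\rm reg}-2\eps^2\chi u_b}\,.
\]
Drop the constant $-1$ and rescale, writing $\mu=\eps/\lambda$. We obtain
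\[
\tfrac12(C-A)+o(1)+\bigl(1+o(1)\bigr)\,\mu^2\chi\,u_b(\sqrt A/\mu).
\]
Here each $o(1)$ is a smooth function of $A$, $C$, $\theta$ and $\mu^2\chi u_b$ which tends to $0$ with all its derivatives. For $\mu=1$ this gives (ii). For $\mu\to0$ the proof of Lemma \ref{strip} gives (iii). \qed

\section{Ergodicity}

We first fix the parameters. Choose $b_0>0$ so small that for $|b|\le b_0$ the maps $\Phi_{1,b}$ lie in $\mathcal N$ and $\partial_b\tau>0$. Then $\tau$ has opposite signs at $\pm b_0$.

As $a\to0$ we have $\chi_a\to1$ in $L^1$. So $\Phi_{\chi_a,b}\to\Phi_{1,b}$ smoothly on compact sets, together with the derivative in $b$. Fix $a$ so that $\Phi_{\chi_a,b}$ has the properties just listed. By Lemma \ref{limits}(ii), so does $\hat f$ for all small $\eps$. Choose $b=b(\eps)$ so that $\tau(\hat f)=0$.

Transport $(Q,\ell)$ to $L_{\eps^4}$ and multiply by $\eps^2$. The resulting pair satisfies the estimates of Lemma \ref{form}(iii) as $\rho/\eps\to\infty$. There is a $\delta_1>0$ such that, for all small $\eps$,
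\begin{equation}\label{outer}
f\text{ is monotone on }\{R\eps\le\rho\le\delta_1\}\text{ and maps this set into }\{\rho>\eps\}.
\end{equation}
Otherwise (\ref{outer}) would fail along a sequence of points with $\eps\to0$ and $\rho\to0$. If $\rho/\eps$ is bounded along a subsequence, this contradicts Lemma \ref{limits}(ii) and the choice of $R$. If $\rho/\eps\to\infty$, it contradicts Lemma \ref{limits}(iii).

Now place $\Pi$ in the Poincar\'e disc, with metric $\nu(q)|dq|^2$. The level $\frac12$ of (\ref{Heps}) is $\Sigma_{W_\eps}$, where
\[
W_\eps=\nu\,\bigl(1-2\eps^4V-2\eps^2\chi u_b\bigr).
\]
Near $\partial\Pi$ the function $V$ is strictly decreasing along an inward vector field. (At a vertex, all three $d_j$ increase along the bisector.) Also $\eps^4V=O(\eps^2)$ on the support of the last term. So for small $\eps$, both $D=\{\eps^4V\le1\}$ and $\{W_\eps\ge0\}$ are smooth discs, and $0$ is a regular value of $W_\eps$. Therefore $\Sigma_W\cong S^3$ for all $W$ near $W_\eps$.

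Each such $W$ has its own return map, with rescaled version $\hat f_W$. Put $\tau(W)=\tau(\hat f_W)$. For a large fixed $N$ this is a $C^1$ function near $W_\eps$ in $C^N(D)$. It vanishes at $W_\eps$, and $d\tau\ne0$ there because $\partial_b\tau>0$.

Where $W>0$, the trajectories in $\Sigma_W$ are the geodesics of the Jacobi metric $W|dq|^2$. A tangent vector to $\Sigma_W$, taken modulo the flow, corresponds to a normal Jacobi field $(y,y')$. The quadratic form $J=yy'$ has derivative $y'^2-Ky^2$, where $K$ is the curvature.

Call a segment of a trajectory, with both ends over $\{W>0\}$, {\sc increasing} if $J$ at its end, pulled back to its beginning, exceeds $J$ there by a positive definite form. This property is preserved by concatenation and by time reversal. It holds for segments lying in a region of negative curvature. By unfolding, it holds for all billiard segments of positive length.

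For the billiard, at the section $\theta=0$,
\begin{equation}\label{JQ}
J=\delta s\,\delta p_s=Q_\infty .
\end{equation}
Indeed, if $p_s=\sin\gamma$, then $y=\cos\gamma\,\delta s$ and $y'=\delta\gamma$.

Let $\Pi_\delta$ be the set of points of $\Pi$ at distance greater than $\delta$ from $\partial\Pi$, and call its complement the {\sc collar}. Fix $\delta$ so small that $\Gamma^\pm$ are the only complete billiard trajectories in the collar. This is possible. For small $\delta$, compactness shows that an unfolded geodesic lying in the $\delta$-neighborhood of the mirrors is everywhere nearly tangent to a mirror. It then follows one mirror forever, and so coincides with it.

\begin{proposition}\label{prop}
For small $\eps$ there is a neighborhood of $W_\eps$ in $C^N(D)$ in which every smooth $W$ with $\tau(W)=0$ has these two properties.
\begin{enumerate}
\item[(a)] Every segment of positive length with both ends over $\Pi_\delta$ is increasing.
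\item[(b)] Almost every trajectory passes over $\Pi_\delta$.
\end{enumerate}
\end{proposition}

{\bf Proof.} If not, there are $\eps_n\to0$ and counterexamples $W_n$ as close to $W_{\eps_n}$ as we please. Parametrize their flows by the Hamiltonians $(|p|^2-W_n)/2\nu$. We take $W_n$ close enough that three things hold.
\begin{itemize}
\item The conclusions of Lemma \ref{limits}(i) hold for these flows.
\item The Jacobi metrics have negative curvature on $\Pi_{\delta/2}$.
\item The return map $f_n$ satisfies (\ref{outer}), and $\hat f_n\in\mathcal N$.
\end{itemize}
By Lemma \ref{stable}, $f_n$ is then monotone on $\{\rho\le\delta_1\}$, apart from one fixed point, for a pair $(Q_n,\ell_n)$. Where $\rho$ is bounded below, $Q_n\to Q_\infty$.

There is a $T_1\ge1$ with the following property for all large $n$. If a segment lies over the collar, then after an interval of length $T_1$ is removed from each end, what remains follows $\Gamma^+$ or $\Gamma^-$ closely. In the first case it crosses the section once per turn, always with $\rho\le\delta_1$. Indeed, if no $T_1$ worked, Lemma \ref{limits}(i) would produce a complete billiard trajectory in the collar other than $\Gamma^\pm$. The case of $\Gamma^-$ reduces to that of $\Gamma^+$ by time reversal.

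In particular, up to time reversal, the trajectories which never leave the collar meet the section in an $f_n$-invariant subset of $\{\rho\le\delta_1\}$. On this set $\ell_n$ is continuous and strictly increasing along orbits, except at the fixed point. By Poincar\'e recurrence the set has area zero. So (b) holds for large $n$, and it must be (a) that fails.

A segment as in (a) can be cut into finitely many pieces of two kinds. Those of the first kind lie over $\Pi_{\delta/2}$, and are increasing. Those of the second kind are excursions: they lie over the collar, have both ends over $\partial\Pi_\delta$, and reach $\partial\Pi_{\delta/2}$. So for each large $n$ some excursion is not increasing.

If these excursions have bounded durations, a subsequence converges, with its linearized flow, to a billiard segment of positive length. That segment is increasing, which is a contradiction.

So we may assume that the durations tend to infinity and that the middle parts follow $\Gamma^+$. Cut each excursion at the first and last crossings of the section in its middle part. Between the two cuts $Q_n$ increases, by monotonicity.

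The initial piece has bounded duration, at least $1$. Along a subsequence it converges to a billiard segment which starts on $\partial\Pi_\delta$, and so is not part of $\Gamma^\pm$. Hence the linearized flows converge, and $\rho$ is bounded below at the cut. By (\ref{JQ}), $Q_n$ at the cut converges to the billiard's form $J$. For large $n$, therefore, $Q_n$ at the first cut exceeds $J$ at the beginning of the excursion by a positive definite form. In the same way, $J$ at the end exceeds $Q_n$ at the last cut.

Adding the three inequalities shows that the excursion is increasing. This is again a contradiction. \qed

\medskip
We use the following special case of the criterion of Katok and Burns \cite[\S4]{KB}. It builds on \cite{Wo}, and in dimension three on \cite{BG2}.

\begin{quote}\em
Consider a smooth Reeb flow on a closed three-manifold, and a connected open set $\mathcal U$ which almost every trajectory meets. Let $J$ be a continuous field of quadratic forms of signature $(1,1)$ on the contact planes over $\mathcal U$. Suppose that $J$ strictly increases on nonzero vectors along every segment of positive length with both ends in $\mathcal U$. Then the flow has nonzero Lyapunov exponents and is Bernoulli for the contact volume.
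\end{quote}

{\bf Proof of Theorem \ref{thm2}.} Fix $\eps$ as in Proposition \ref{prop}, and let $W$ be as there. On $\Sigma_W$ consider the form
\[
\alpha=p\cdot dq+\kappa\,d(p\cdot\nabla W).
\]
Its value on the Hamiltonian vector field is
\[
|p|^2+\kappa\bigl(\tfrac12|\nabla W|^2+\mathrm{Hess}\,W(p,p)\bigr).
\]
This is positive for small $\kappa>0$, because $\nabla W\ne0$ where $p=0$. So $\alpha$ is a contact form, and our flow is a time change of its Reeb flow. Apply the criterion, taking for $\mathcal U$ the part of $\Sigma_W$ over $\Pi_\delta$. We conclude that {\em $\Sigma_W$ is fully chaotic for every smooth $W$ near $W_\eps$ with $\tau(W)=0$.}

It remains to arrange that the condition $\tau=0$ can be met by adding a constant. For this we use our freedom in choosing the conformal coordinate. Regard $q$ as complex, and put $\tilde q=q+tP(q)$, where $P$ is a polynomial and $t\in\mathbb C$ is small. This change of coordinate replaces $W$ by $\widetilde W=W/|1+tP'|^2$. It identifies $\Sigma_W$ with $\Sigma_{\widetilde W}$, up to a time change. Adding $c$ to $\widetilde W$ corresponds to adding $c\,|1+tP'|^2$ to $W$.

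Suppose that the differential $d\tau$ at $W_\eps$ annihilated all the functions $|1+tP'|^2$. Then it would annihilate every $|P'|^2$, and by polarization the real and imaginary parts of every $q^i\bar q^{\,j}$. These span a dense subspace of $C^N(D)$, which contradicts $d\tau\ne0$.

So we can choose a coordinate $\tilde q$ in which $\partial_c\,\tau(\widetilde W_\eps+c)\ne0$ at $c=0$. Let $W_*=\widetilde W_\eps$, defined on the image of $D$. For every $W$ near $W_*$, the implicit function theorem gives a small $c(W)$ with $\tau(W+c(W))=0$. \qed

\section{Quantization: ergodicity of the sub-Laplacian}

The quantum Hamiltonian of \cite{MSS} is the element $\widetilde H=\frac12\sum X_i^2$ of the universal enveloping algebra. Montgomery, Shapiro and Stolin showed that its centralizer is minimal in their example, and took this as a sign of quantum chaos. For our groups we can prove a statement about the eigenfunctions.

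Let $F$ be one of the polynomials found in the proof of Theorem \ref{thm1}. Let $E$ be its fully chaotic energy, and let $m_E$ be the normalized Liouville measure on $\{H=E\}$. The irreducible representation $\pi_\hbar$ attached to the orbit of $(0,F/\hbar)$ acts on $L^2(\R^2)$ by
\[
X_1\mapsto\partial_1,\qquad X_2\mapsto\partial_2,\qquad Z_{jl}\mapsto\frac{i}{\hbar}\,\partial_1^j\partial_2^lF .
\]
Consequently
\[
-\hbar^2\pi_\hbar(\widetilde H)=\tfrac12\bigl(-\hbar^2\Delta+F^2\bigr).
\]
This operator has discrete spectrum. Let $\psi_1,\dots,\psi_{n(\hbar)}$ be an orthonormal basis of eigenfunctions for its eigenvalues in $[E-\sqrt\hbar,E+\sqrt\hbar]$.

\begin{theorem}
For every $F$ in a nonempty open set of polynomials of degree $d$, and every $\phi\in C_c^\infty(T^*\R^2)$,
\[
\lim_{\hbar\to0}\ \frac1{n(\hbar)}\sum_{j=1}^{n(\hbar)}
\Bigl|\langle \mathrm{Op}_\hbar(\phi)\psi_j,\psi_j\rangle-\int\phi\,dm_E\Bigr|=0 .
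\]
In particular, for all but a vanishing proportion of the $j$, the densities $|\psi_j|^2$ become uniformly distributed, with respect to area, in the disc $\{F^2\le2E\}$.
\end{theorem}

{\bf Proof.} Helffer, Martinez and Robert \cite{HMR} prove this limit for a semiclassical Schr\"odinger operator with a confining polynomial potential under two hypotheses. The level $\{H=E\}$ must be compact, regular and ergodic. The spectral windows must shrink to $E$ and have width at least of order $\hbar$. The first hypothesis is Theorem \ref{thm1}, and the second holds by our choice of windows.

For the last statement, note that $\int\delta(H-E)\,dp=2\pi$ wherever $F^2<2E$. So $m_E$ projects to normalized area on that disc. \qed

\end{document}
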